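\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}

\begin{document}
\title{Irreducibility of Rational Curve Loci on General Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational plane curves of degree $d$ with multiplicities $m_1,\dots,m_n$ at very general points are shown to form an irreducible (or empty) variety whenever $\sum m_i\le 3d-200\,d^{2/3}$. Neither the number of points nor the individual multiplicities are otherwise restricted. Since no such curves exist when $\sum m_i\ge 3d$, this solves the genus zero Severi problem for general rational surfaces in a range which is asymptotically the whole range. The same bound gives the irreducibility of equisingular families of rational plane curves with ordinary singularities.
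\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Our aim is to prove that the loci of rational curves on a general complex rational surface are irreducible, apart from a narrow band of classes. Let $X_n$ be the blowup of the plane at $n$ very general points. For a class $\beta=dH-\sum m_iE_i$ with $d\ge1$, put
\[
k(\beta)=(-K\cdot\beta)=3d-\textstyle\sum m_i ,
\]
and let $\R_\beta\subset|\beta|$ be the locus of integral rational curves. Crauder and Miranda \cite{CM} built the quantum product from loci of this kind. G\"ottsche and Pandharipande \cite{GP} showed that $\R_\beta$ is empty when $k(\beta)\le0$, and that for $k(\beta)\ge2$ its degree is a Gromov--Witten invariant. We prove the following (Theorem \ref{main}).

\medskip
\noindent{\bf Theorem.} {\em If $k(\beta)\ge200\,d^{2/3}$, then $\R_\beta$ is empty or irreducible of dimension $k(\beta)-1$.}
\medskip

Irreducibility is a question of Severi type. It is known in every genus for the plane \cite{Harris} and for Hirzebruch surfaces \cite{Tyomkin}. In genus zero Testa \cite{Testa} settled it for Del Pezzo surfaces, that is, for $n\le8$. For arbitrary $n$, Greuel, Lossen and Shustin \cite{GLS} obtained irreducibility under an upper bound on the number of nodes, which keeps the curves far from rational. Testa's method is to break a curve into pieces of small anticanonical degree and to classify the pieces. From nine points on there are infinitely many such pieces, of unbounded degree and arithmetic genus. We avoid classifying them, by trading components between pieces until one of the pieces becomes a line.

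In Section \ref{pencils} we place the points on a smooth cubic, a specialization used in \cite{GP} and attributed there to Koll\'ar and to Caporaso and Harris. We then prove the lemma which makes the trades possible. As in Noether's treatment of Cremona transformations, it exploits an adjoint class which is not effective. In Section \ref{evaluation} we show that evaluation maps have irreducible fibers. This excludes families pushed forward from another surface, the kind of obstruction which Dedieu \cite{Dedieu} pointed out for K3 surfaces. It also allows us to multiply families in Section \ref{products}. The use of chains of free curves and of the Stein factorization follows Testa, and Lehmann and Tanimoto \cite{LT}.

Section \ref{rulings} disposes of the classes which are close to a ruling. Section \ref{lines} is the core of the paper: for all other classes, every family is divisible by a large power of the family of lines, or of plane sections of a quadric. In Section \ref{irreducibility} we exchange these for one fixed family of high degree, and conclude by induction. Finally in Section \ref{consequences} we move the points off the cubic and draw some consequences.

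The theorem is asymptotic. Its hypothesis forces $d\ge(200/3)^3$, and we have not tried to optimize the constant. We do not settle the range $2\le k(\beta)<200\,d^{2/3}$, nor the question left open in \cite{GP} of whether the curves with $k(\beta)=1$ are always immersed.

\section{Pencils of rational curves}\label{pencils}

Let $G$ be a smooth plane cubic and $p_1,\dots,p_n$ points of $G$, the whole configuration being very general. Until Section \ref{consequences} we work on the blowup $Y$ of these points. The proper transform of the cubic, also called $G$, is anticanonical. Restriction from $\operatorname{Pic}Y$ to $\operatorname{Pic}G$ is injective, and so
\begin{equation}\label{positive}
k(C)\ge1\quad\text{for every irreducible curve }C\ne G.
\end{equation}
A quadratic transformation centered at three of the points presents $Y$ in the same way again. By adding points of multiplicity zero we may assume that $n\ge9$.

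We use the standard deformation theory of rational curves \cite[II.3, II.7]{Kollar}. Every component of $\overline M_{0,0}(Y,\gamma)$ has dimension at least $k(\gamma)-1$. A rational curve through a very general point is free. A tree of free curves is unobstructed, so it lies on a single component, of dimension $k(\gamma)-1$, and its nodes can be smoothed independently. The evaluation map is smooth along a free curve. Together with \eqref{positive}, these facts show that every nonempty $\R_\gamma$ on $Y$ has pure dimension $k(\gamma)-1$.

\begin{definition}
A {\em family} of class $\gamma$, where $k(\gamma)\ge2$, is an irreducible component of $\overline M_{0,0}(Y,\gamma)$ whose general point is a birational map from $\PP^1$ onto its image. Its {\em free members} are the free maps of this kind. A family is {\em big} if $k\ge3$. A {\em splitting} of a family is a stable map $C_1\cup C_2$ belonging to it, with two components, each birational onto its image.
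\end{definition}

We use one letter for a family and its class. The general member of a family is free and immersed \cite{AC}, and avoids any given finite set. A family $P$ is nef, and $(P\cdot P)\ge k(P)-2$ by adjunction. By the Hodge index theorem, two families have positive intersection number unless both are the same {\em ruling}, that is, the same pencil of smooth rational curves of square zero.

Given a family $P$, with $k=k(P)$, choose a very general member and $k-2$ very general points on it. These form a very general point of $Y^{k-2}$. Deforming the member while keeping the points, and making a finite base change, we obtain stable maps
\[
\Sigma\to T,\qquad g:\Sigma\to Y
\]
over a smooth complete curve $T$. Here $g$ is surjective and each fixed point gives a section. We call this a {\em pencil} in $P$.

A rational curve $C$ contains at most $k(C)-1$ of the fixed points. Hence a reducible fiber has at most two noncontracted components, and then by stability no contracted ones. The same count shows that it is a splitting $C_1\cup C_2$, that $C_i$ contains exactly $k(C_i)-1$ of the points, and that none of the points lies on both. The surface $\Sigma$ has only singularities of type $A$, so intersection numbers on it are defined over $\mathbb Q$. A class orthogonal to all components of all fibers is numerically a multiple of a fiber.

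\begin{lemma}\label{break}
Let $P$ be a family.
\begin{itemize}
\item[(a)] If $k(P)\ge4$, then $P$ has a splitting into two distinct free curves.
\item[(b)] If $F$ is a ruling and $(P\cdot F)\ge2$, then $P$ has a splitting with $(C_1\cdot F)>0$ and $(C_2\cdot F)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is bend-and-break. Two of the fixed points give disjoint sections $s_1,s_2$ which are contracted by $g$, so $(s_1-s_2)^2<0$. Thus some fiber separates them. Both of its components contain a very general point, and so are free.

For (b), let $\phi:Y\to\PP^1$ be the ruling and $a=(P\cdot F)$. Suppose that there is no such splitting. Composing with $\phi$ and stabilizing then maps $T$ into the space $M_{0,0}(\PP^1,a)$ of covers with smooth domain. This space is affine, being the quotient by $\operatorname{PGL}_2$ of the complement of the resultant. So the branch points of the covers are constant.

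Let $x$ be a ramification point on the chosen very general member. Then $d(\phi\circ g)$ vanishes at $x$. However $\phi$ is a submersion at $g(x)$. Also $x$ is not one of the fixed points, and the first order deformation of the member along the pencil is a section of the normal bundle $\mathcal O(k-2)$ vanishing only at the fixed points. So, before the base change, $g$ is a local isomorphism at $x$. This is a contradiction.
\end{proof}

The next lemma produces a splitting which is unbalanced in a prescribed direction, and whose smaller part can be handed over to a prescribed family.

\begin{lemma}\label{key}
Let $y$ be a rational divisor class which is not a nonnegative combination of classes of curves. Let $P$ and $A$ be families with
\[
(y\cdot P)=0,\qquad (y\cdot A)\ge0,\qquad (A\cdot P)>0 .
\]
Then $P$ has a splitting $C_1\cup C_2$ with $(y\cdot C_1)<0$ and $(A\cdot C_1)>0$.
\end{lemma}

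\begin{proof}
Take a pencil in $P$. In each reducible fiber choose a component $C_t$ with $(y\cdot C_t)\le0$. Put $a_t=(y\cdot C_t)/C_t^2\ge0$, the square being taken on $\Sigma$. Then $g^*y-\sum a_tC_t$ is orthogonal to all fiber components, so it is $c$ times a fiber for some $c\in\mathbb Q$. Pushing forward gives
\[
(\deg g)\,y=\sum a_t\,g_*C_t+cP .
\]
The assumption on $y$ forces $c<0$. Intersecting with $A$ we find
\[
\sum a_t(A\cdot C_t)=(\deg g)(y\cdot A)-c\,(A\cdot P)>0 .
\]
Hence $a_t>0$ and $(A\cdot C_t)>0$ for some $t$.
\end{proof}

\section{Fibers of the evaluation map}\label{evaluation}

Let $\U_P$ be the universal curve over the free members of $P$. It is smooth and irreducible, and the evaluation map $\U_P\to Y$ is smooth.

\begin{proposition}\label{fibers}
If $P$ is big, the general fiber of $\U_P\to Y$ is irreducible.
\end{proposition}

\begin{proof}
Let $Z$ be the normalization of $Y$ in the algebraic closure of $\mathbb C(Y)$ in $\mathbb C(\U_P)$. We must show that $Z\to Y$ has degree one. The evaluation map factors through $Z$. It has local analytic sections through every point and $Z$ is normal, so $\U_P$ maps into the \'etale locus $Z^\circ$ of $Z\to Y$.

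Choose a resolution $Z'\to Z$ which is an isomorphism over $Z^\circ$, and for which the reduced preimage $G'$ of $G$ has simple normal crossings. Let $h:Z'\to Y$ be the induced map. The two-form with a simple pole on $G$ pulls back to a logarithmic form. Therefore
\[
K_{Z'}+G'\sim R,
\]
where $R$ is effective and disjoint from $Z^\circ$.

A general member of $P$ lifts to a rational curve $C'\subset Z^\circ$. We have $(K_{Z'}\cdot C')=-k(P)\le-3$, and so $(C'\cdot C')>0$. Thus $Z'$ is ruled, and since $C'$ is contracted by the Albanese map, $Z'$ is rational. Since $(R\cdot C')=0$, the system $|R|$ has no moving part. Taking residues we obtain
\[
h^0(\omega_{G'})=h^0(K_{Z'}+G')=1 .
\]

Now $h^0(\omega_{G'})$ is the sum of the genera of the components of $G'$ and of the first Betti number of its dual graph. A component dominating $G$ has positive genus. So there is exactly one such component $G_1$, it has genus one, and the dual graph has no cycles. The curve $C'$ meets $G'$ inside $Z^\circ$, so $h$ is \'etale at the general point of $G_1$. Therefore $G_1\to G$ is an unramified cover of degree $\deg h$.

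Let $x\in G$. The $\deg h$ points of $G_1$ over $x$ lie in different connected components of $h^{-1}(x)$, for otherwise the dual graph would contain a cycle. Hence $Z$ has $\deg h$ points over $x$. The branch curve of $Z\to Y$ therefore misses $G$, and it is empty by \eqref{positive}. By purity the cover is \'etale, and $Y$ is simply connected.
\end{proof}

\section{The product of families}\label{products}

Let $A$ be a big family and $P$ any family. The projection $\U_A\times_Y\U_P\to\U_P$ is smooth, and its general fiber is irreducible by Proposition \ref{fibers}. So all the stable maps made by joining a free member of $A$ to a free member of $P$ lie on one component of the moduli space. This component is a family, because a deformation of a map with reduced image cycle is birational. We call it $AP$.

\begin{lemma}\label{trees}
Let $A$ be big. The product $AP_1\cdots P_s$ is independent of the order of the factors, and contains every tree whose components are distinct free members of $A,P_1,\dots,P_s$. If $P$ has a splitting into distinct free members of $Q$ and $Q'$, then $AP=AQQ'$.
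\end{lemma}

\begin{proof}
Given a tree, smooth its nodes one at a time, working outward from the member of $A$. This shows that the tree lies in the product taken in the corresponding order.

Given a splitting of $P$ as in the statement, attach a member of $A$ to the component from $Q$. The resulting chain lies in $(AQ)Q'$. Smoothing the other node first shows that it lies in $AP$. It lies on only one component, so $AP=(AQ)Q'$, and by symmetry $AP=(AQ')Q$.

Any $Q,Q'$ with $(Q\cdot Q')>0$ arise in this way, by joining two members and smoothing. If $(Q\cdot Q')=0$ then $Q=Q'$. So adjacent factors always commute. Finally $AP=PA$ when both are big, so any big factor may be put first.
\end{proof}

Every product written below has at least one big factor. The next lemma moves the parts of a splitting from one factor to another. It applies even if these parts are rigid and not immersed.

\begin{lemma}\label{regroup}
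Let $C_1\cup C_2$ be a splitting of $P$, and let $A$ be a family with $(A\cdot C_1)>0$.
\begin{itemize}
\item[(a)] Let $B$ be a family with $(B\cdot C_2)>0$, and suppose that one of $A,P,B$ is big. Then $APB=A'B'$, for big families $A'$ and $B'$ of classes $A+C_1$ and $B+C_2$.
\item[(b)] Suppose that $A$ is big, $C_1$ is a $(-1)$-curve, and $C_2$ is a free member of a family $Q$. Then $AP=A'Q$, for a big family $A'$ of class $A+C_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $M=APB$. Attach a general member $C_0$ of $A$ to $C_1$, and a general member $C_3$ of $B$ to $C_2$. This gives a chain $\xi$ with four components. Deform $C_1\cup C_2$, with its two attaching points, to a general member of $P$. The curves $C_0$ and $C_3$ can follow the attaching points, since their evaluation maps are smooth. So $\xi\in M$, by Lemma \ref{trees}.

The locus in $M$ where the middle node persists is locally defined by one equation, and so has dimension $k(M)-2$ at $\xi$. A nearby map in this locus has $c$ components, with $2\le c\le4$. Each is birational onto its image, because the cycles $C_0+C_1$ and $C_2+C_3$ are reduced. The images are distinct, except perhaps for the middle two when $c=4$. Such maps depend on at most $k(M)-c$ parameters, or on at most $k(M)-3$ in the exceptional case.

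Hence the general map in the locus has $c=2$, and both of its components are general in their families $A'$ and $B'$. They are therefore free, and $M=A'B'$.

(b) Use the same argument, omitting $C_3$.
\end{proof}

\begin{lemma}\label{factor}
Every big family can be written as
\[
A_1\cdots A_s\,P_1\cdots P_t,\qquad s\ge1,\quad k(A_i)\in\{3,4\},\quad k(P_j)=2 .
\]
One can arrange that either $t\le1$, or all the $P_j$ are equal to one ruling $F$ and $(A_i\cdot F)=1$ for all $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{break}(a), a family with $k\ge5$ is a product of two families, one of them big. So factorizations exist. Choose one with $s$ maximal, and suppose that $t\ge2$.

If two of the $P_j$ had positive intersection number, Lemma \ref{trees} would let us replace them by one family with $k=4$, increasing $s$. So they all equal one ruling $F$. If $(A_i\cdot F)\ge2$, then Lemmas \ref{break}(b) and \ref{regroup}(a) write $FA_iF$ as a product of two big families. Factoring these again increases $s$.
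\end{proof}

\section{Classes close to a ruling}\label{rulings}

From now on $F=H-E_1$. The singular fibers of this ruling are $E_j+E_j'$ for $j\ge2$, where $E_j'=H-E_1-E_j$.

\begin{proposition}\label{close}
Let $a=(\beta\cdot F)$. If $k(\beta)\ge4a+3$, there is at most one family of class $\beta$.
\end{proposition}

\begin{proof}
Factor such a family as in Lemma \ref{factor}. At most $a$ factors differ from $F$, so $F$ occurs at least twice. The factorization is therefore
\begin{equation}\label{sections}
A_1\cdots A_aF^t,\qquad (A_i\cdot F)=1,\quad k(A_i)\in\{3,4\}.
\end{equation}
Every irreducible member of $|A_i|$ is a section of the ruling, so the family $A_i$ is determined by its class. That class is determined by the set $J_i$ of those $j\ge2$ with $(A_i\cdot E_j)=1$. Indeed $J_i$ fixes it up to a multiple of $F$, and $k(F)=2$. Each $j$ belongs to exactly $m_j$ of the sets $J_i$.

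Suppose that $j\in J_1$ and $j\notin J_2$. Apply Lemma \ref{regroup}(a) to $A_1FA_2$ and the splitting $E_j\cup E_j'$. If a new factor has $k=5$, split a copy of $F$ from it by Lemma \ref{break}(a). We obtain another factorization \eqref{sections} of the same family, in which $j$ has moved from $J_1$ to $J_2$. Every factorization \eqref{sections} has $t\ge2$, so such moves can be repeated. They connect any two systems of sets with the given $m_j$. Hence any two families of class $\beta$ have a common factorization.
\end{proof}

\section{Splitting off lines}\label{lines}

In this section $\beta$ is a fixed class. We write $k=k(\beta)$ and $a=d-m_1$, and assume that
\begin{equation}\label{setup}
\begin{gathered}
m_1\ge\dots\ge m_n\ge0,\qquad m_1+m_2+m_3\le d,\\
200\,d^{2/3}\le k\le4a+2 .
\end{gathered}
\end{equation}

We choose a minimal model $S$ of $Y$, a class $L$, and an integer $r$ as follows.
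\begin{itemize}
\item If $m_2\le a/2$, then $S=\PP^2$, $L=H$ and $r=3$.
\item If $m_2>a/2$, we contract $E_2',E_3,\dots,E_n$ to obtain $S=\PP^1\times\PP^1$. Then $L=2H-E_1-E_2$ is the class of bidegree $(1,1)$, and $r=2$.
\end{itemize}
Let $e_i$ be the contracted curves, so that $-K=rL-\sum e_i$. Write $\deg\gamma=(L\cdot\gamma)$. A nef class satisfies $k(\gamma)\le r\deg\gamma$, with equality exactly when it is pulled back from $S$. The {\em slope} of a family $P$ is $\deg P/k(P)$; it is at least $1/r$.

Put
\[
u=d^{1/3}/200,\qquad \lambda=\lceil12u\rceil,\qquad \Delta=90\lambda^2 .
\]
Since $k\le3d$ we have $u\ge1/3$, and so $4\le\lambda\le15u$. From $d=8\cdot10^6u^3$ and $k\ge8\cdot10^6u^2$ we get
\begin{equation}\label{numbers}
d/k\le u,\qquad \Delta\le k/18,\qquad 4\lambda\Delta\le d/6 .
\end{equation}
We say that a big family has {\em defect at most $x$} if its class is $\beta-\delta$, with $\delta$ nef and $\deg\delta\le x$.

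\begin{lemma}\label{absorb}
Let $B$ have defect at most $\Delta$. If $\Gamma$ is a rational curve with $0<\deg\Gamma\le4\lambda$, then $(B\cdot\Gamma)\ge k/18$.
\end{lemma}

\begin{proof}
With $m_{n+1}=0$ we have
\begin{multline*}
\beta=(d-m_1-m_2-m_3)H+(m_1-m_2)F+(m_2-m_3)(2H-E_1-E_2)\\
+\sum_{l\ge3}(m_l-m_{l+1})(G+E_{l+1}+\dots+E_n).
\end{multline*}
The coefficients are nonnegative, and their sum is $d-m_2-m_3\ge d/3$. If $\Gamma$ is not an $E_j$, an $E_j'$ or a fiber of $F$, it meets each of the classes on the right positively. Then $(\beta\cdot\Gamma)\ge d/3$. In the remaining cases $\deg\Gamma=1$, and the choice of $S$, together with $m_3\le a/2$, gives $(\beta\cdot\Gamma)\ge a/2\ge k/9$.

Pushing forward to $S$ shows that $(\delta\cdot\Gamma)\le\deg\delta\,\deg\Gamma$. Thus $(B\cdot\Gamma)$ is at least $d/3-4\lambda\Delta$ in the first case and $k/9-\Delta$ in the second. Both are at least $k/18$, by \eqref{numbers}.
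\end{proof}

By a {\em piece} of a big family $B$ we mean a family $P$ with $k(P)\le4$ such that $B=PB'$ for some big $B'$. The slope of a piece lies in $\frac1{12}\mathbb Z$.

\begin{lemma}\label{start}
A big family of defect at most $\Delta$ has a big piece of slope at most $\lambda$.
\end{lemma}

\begin{proof}
Call the family $B$, and factor it as in Lemma \ref{factor}. We have $\deg B\le2d$ and $k(B)\ge k-3\Delta\ge5k/6$. If $t\le k/3$, then $\sum k(A_i)\ge k/6$.

If $t>k/3$, all the $P_j$ equal one ruling $F'$, of degree at most $2d/t\le6u\le\lambda$. Then $s=(B\cdot F')\ge k/18$ by Lemma \ref{absorb}, and again $\sum k(A_i)\ge k/6$.

In both cases $s\ge2$, and some $A_i$ has slope at most $12d/k\le\lambda$.
\end{proof}

We now lower the slope step by step, until it reaches its minimum.

\begin{proposition}\label{descent}
The family $L$ is a piece of every big family of defect at most $42\lambda^2$.
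\end{proposition}

\begin{proof}
For $0\le i\le i_0=12\lambda-12/r$, consider the statement
\begin{itemize}
\item[$(S_i)$] every big family of defect at most $\Delta-4\lambda(i+1)$ has a piece of slope at most $\lambda-i/12$.
\end{itemize}
Lemma \ref{start} gives $(S_0)$. Assume $(S_i)$, and put
\[
\theta=\lambda-i/12,\qquad y=L+\theta K .
\]
Thus $(y\cdot\gamma)=\deg\gamma-\theta k(\gamma)$. Let $B$ have defect at most $\Delta-4\lambda(i+2)$, and suppose that every piece of $B$ has slope at least $\theta$. Among the big pieces of $B$ choose one, $A$, with $(y\cdot A)$ minimal. We claim that
\begin{equation}\label{claim}
\theta=1/r\quad\text{and}\quad (y\cdot A)=0 .
\end{equation}

By Lemma \ref{start} we have $0\le(y\cdot A)\le4(\lambda-\theta)$, and so $\deg A\le4\lambda$. Hence $(S_i)$ applies to the complementary factor. It gives
\[
B=APB'',
\]
where $B''$ is big, $k(P)\le4$, and $P$ has slope at most $\theta$. Since $P$ is a piece of $B$, we have $(y\cdot P)=0$. Also $\deg P\le4\lambda$, so $B''$ has defect at most $\Delta$.

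Suppose that \eqref{claim} fails. We show that $P$ has a splitting $C_1\cup C_2$ with $(y\cdot C_1)<0$ and $(A\cdot C_1)>0$.
\begin{itemize}
\item If $\theta>1/r$, then $(y\cdot L)<0$ and $L$ is nef, so Lemma \ref{key} applies.
\item If $\theta=1/r$ and $(y\cdot A)>0$, then $y=\frac1r\sum e_j$, so $(A\cdot e_j)>0$ for some $j$. The family $P$ is pulled back from $S$, so it is $L$ or a ruling of $S$. A general member through the image of $e_j$ gives a splitting with $C_1=e_j$.
\end{itemize}

Now $(y\cdot C_2)>0$, so $0<\deg C_2\le4\lambda$, and $(B''\cdot C_2)>0$ by Lemma \ref{absorb}. Lemma \ref{regroup}(a) then gives $B=A'B'$, with both factors big and $(y\cdot A')<(y\cdot A)$. Factor $A'$ by Lemma \ref{factor}. All its factors are pieces of $B$, so $y$ is nonnegative on each of them. A big factor $A_1$ therefore satisfies
\[
(y\cdot A_1)\le(y\cdot A')<(y\cdot A).
\]
This contradicts the choice of $A$, and proves \eqref{claim}.

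If $i<i_0$ then $\theta>1/r$, so no such $B$ exists. This is the statement $(S_{i+1})$. If $i=i_0$, the assumption on the slopes of the pieces holds automatically. Then \eqref{claim} says that $A$ is a big family with $k\le4$ pulled back from $S$, so $A=L$. The defect allowed at this stage is $\Delta-4\lambda(i_0+2)\ge42\lambda^2$.
\end{proof}

Since $\deg L\le2$, repeated application gives the following.

\begin{corollary}\label{power}
If $w\le21\lambda^2$, every family of class $\beta$ is of the form $L^wB$, with $B$ big.
\end{corollary}

\section{Irreducibility for points on a cubic}\label{irreducibility}

For the next two lemmas we keep the assumptions \eqref{setup}. Put $\mu_i=(\beta\cdot e_i)$, and number the $e_i$ so that $\mu_1\ge\mu_2\ge\cdots$. Let $q_i\in S$ be the image of $e_i$. Let $\nu=K_S^2$, which is $9$ or $8$, and put $\mu=\sum_{i\ge\nu}\mu_i$.

\begin{lemma}\label{divide}
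Let $D$ be a family of class $wL-\sum a_ie_i$, with $w\le21\lambda^2$ and $a_i\le\mu_i$. Then every family $M$ of class $\beta$ is of the form $DB$, with $B$ big.
\end{lemma}

\begin{proof}
We use induction on $\sum a_i$. The rational curves of a given class on $S$ form an irreducible variety. So if all $a_i=0$ then $D=L^w$, and Corollary \ref{power} applies.

If $a_j>0$, join $e_j$ to a free member of $D$. Such maps depend on $k(D)-1$ parameters, while the moduli space has dimension at least $k(D)$ there. So we have a splitting of a family $D^+$ of class $D+e_j$. By induction $M=D^+B^+$. Since $(B^+\cdot e_j)=\mu_j-a_j+1>0$, Lemma \ref{regroup}(b) finishes the proof.
\end{proof}

\begin{lemma}\label{exists}
If $\mu\ge72\lambda$, there is a family $D$ of class $wL-\sum a_ie_i$ with
\[
a_i\le\mu_i,\qquad k(D)\le4,\qquad \lambda/2\le w\le5\lambda .
\]
\end{lemma}

\begin{proof}
Let $Y_0$ be the blowup of $S$ at $q_1,\dots,q_\nu$; it is a plane blown up at nine very general points. Put $\kappa=k(L)$, which is $3$ or $4$. Put $l=\lceil\sqrt\lambda/3\rceil$, so that $\lambda/9\le l^2\le\lambda/2$. The translation by $l(e_1-e_2)$ in the affine Weyl group of $Y_0$ sends $L$ to
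\[
L+\kappa l(e_1-e_2)-\kappa l^2K_{Y_0}=wL-\sum_{s=1}^\nu b_se_s .
\]
Here $w=1+\nu l^2$ lies in the required range, and $0\le b_s\le8l^2\le4\lambda$. Elements of the Weyl group are realized by Cremona transformations \cite{Nagata}, so this is the class $L$ for another minimal model of $Y_0$. Its general member is a smooth rational curve transverse to the $e_s$. We obtain an immersion $\PP^1\to S$ with $b_s$ marked points over $q_s$.

The normal bundle, twisted down by the $b=\sum b_s$ marked points, has degree $\kappa-2\ge0$. Hence the evaluation map $M_{0,b}(S,wL)\to S^b$ is smooth at this point.

Next we find disjoint sets of indices $I_1,\dots,I_\nu$ and integers $0\le a_i\le\mu_i$, zero outside these sets, with $\sum_{i\in I_s}a_i=b_s$. If $\mu_\nu\ge4\lambda$, take $I_s=\{s\}$. Otherwise fill the sets in turn with indices $i\ge\nu$, stopping each time the sum of the $\mu_i$ reaches $b_s$. Each set uses less than $8\lambda$ of the total $\mu\ge72\lambda$, so this succeeds.

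Consider the $b$-tuples made of arbitrary points $x_i$ of the image of $G$ in $S$, with $x_i$ repeated $a_i$ times. They form an irreducible variety, which contains the tuple above. A smooth map is open and the $q_i$ are very general. So there is a $(\kappa-1)$-dimensional set of integral rational curves of class $wL$ with at least $a_i$ branches at each $q_i$. Their proper transforms on $Y$ have classes $wL-\sum(a_i+c_i)e_i$, with $c_i\ge0$. The rational curves in such a class depend on $\kappa-1-\sum c_i$ parameters. Hence all $c_i=0$ for the general one.
\end{proof}

Our induction starts from the theorem of Testa \cite{Testa}: on a general Del Pezzo surface of degree one, the birational maps from $\PP^1$ in any class other than $-K$ form an irreducible or empty space.

\begin{theorem}\label{cubic}
On $Y$, a class $\beta$ with $d\ge1$ and $k(\beta)\ge200\,d^{2/3}$ contains at most one family.
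\end{theorem}

\begin{proof}
We use induction on $d$. We may assume that $\beta$ contains a family, so that it is nef, and that the $m_i$ are in decreasing order. If $m_1+m_2+m_3>d$, a quadratic transformation lowers $d$ and preserves $k$. By Proposition \ref{close} we may therefore assume \eqref{setup}. Let $M$ be a family of class $\beta$.

Suppose first that $\mu<72\lambda$. Then $\mu\le18\lambda^2$, so $M=L^\mu B$ by Corollary \ref{power}. The family $L$ has splittings $e_i\cup C$, with $C$ a free member of the unique family $Q_i$ of class $L-e_i$. Applying Lemma \ref{regroup}(b) $\mu$ times gives
\[
M=B'\prod_{i\ge\nu}Q_i^{\mu_i}.
\]
The class of the big family $B'$ depends only on $\beta$, and is orthogonal to $e_i$ for $i\ge\nu$. Contracting these curves gives a general Del Pezzo surface of degree one. By Testa's theorem $B'$ is unique, and so $M$ is unique.

Suppose next that $\mu\ge72\lambda$. Fix a family $D$ as in Lemma \ref{exists}, independently of $M$. By Lemma \ref{divide}, $M=DB$ for a big family $B$ of class $\beta-D$.

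Let $h=(H\cdot D)$. If $S=\PP^2$ then $h=w$. Otherwise $2H=L+E_1+E_2$, so $h\ge w$. In both cases $h\ge\lambda/2\ge6u$. By concavity,
\[
200(d-h)^{2/3}\le200\,d^{2/3}-\frac{2h}{3u}\le k(\beta)-4\le k(B).
\]
So $B$ is unique by induction, and therefore $M$ is unique.
\end{proof}

\section{General points and consequences}\label{consequences}

We return to the blowup $X_n$ of very general points of the plane.

\begin{theorem}\label{main}
If $d\ge1$ and $k(\beta)\ge200\,d^{2/3}$, the locus $\R_\beta$ on $X_n$ is empty or irreducible of dimension $k(\beta)-1$.
\end{theorem}

\begin{proof}
Put $k=k(\beta)$. Specialize $X_n$ to $Y$ over a smooth curve. After a base change, distinct components of $\R_\beta$ on the very general fiber give distinct components of the relative space of stable maps, which is proper over the curve.

Each of these has fibers of dimension at least $k-1$, whose curves pass through $k-1$ general points. By properness it contains a stable map to $Y$ through $k-1$ very general points. The count of Section \ref{pencils} shows that this map has a single component and is birational onto its image. It is therefore a free member of the family of Theorem \ref{cubic}.

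The free members of that family form an irreducible set, along which the relative space is smooth over the base, of relative dimension $k-1$. So only one component of the relative space meets this set.
\end{proof}

In particular the rational curves through $k(\beta)-1$ general points, which are counted by the Gromov--Witten invariant \cite{GP}, form a single orbit under the monodromy of those points. We also obtain, on surfaces which are not Fano, the uniqueness of components along rays which Geometric Manin's Conjecture \cite{LT} leads one to expect for Del Pezzo surfaces.

\begin{corollary}
If $d\ge1$ and $k(\beta)>0$, then $\R_{t\beta}$ is empty or irreducible for every integer $t\ge8\cdot10^6\,d^2/k(\beta)^3$.
\end{corollary}

For example, the construction of Lemma \ref{exists} gives families with $k=3$ and arbitrarily large degree, involving any number $n\ge9$ of points. Their powers deform to $X_n$. So there are nonempty loci covered by the theorem with $\sum m_i/d$ arbitrarily close to $3$.

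Finally we let the singular points move. Varieties of plane curves with ordinary singularities can be reducible \cite{GLS2}, but this does not happen for rational curves in our range.

\begin{corollary}
Let $m_1,\dots,m_n\ge3$ satisfy $\sum m_i\le3d-200\,d^{2/3}$. The integral rational plane curves of degree $d$ whose singularities are ordinary points of multiplicities $m_1,\dots,m_n$, in arbitrary position, together with nodes, form an irreducible or empty variety.
\end{corollary}

\begin{proof}
Let $V$ be the variety of these curves, with the $n$ points labelled. Mark the $b=\sum m_i$ preimages of these points on the normalization. This gives a finite cover of $V$, which is open in the preimage of a diagonal $(\PP^2)^n$ under the evaluation map $M_{0,b}(\PP^2,d)\to(\PP^2)^b$.

The normalization maps are immersions, and their normal bundles twisted down by the marked points have degree $3d-2-b\ge0$. So the evaluation map is smooth along this cover, and every component of $V$ dominates $(\PP^2)^n$. The very general fiber of $V\to(\PP^2)^n$ is open in $\R_\beta$, and is therefore irreducible by Theorem \ref{main}. Hence $V$ is irreducible.
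\end{proof}

\end{document}
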